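# Exact Clustering in Every Tensor Block Model: Instance Optimality and Computational Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known computational limits for high-order clustering concern the worst core tensor of a given separation, or special cores such as one planted block. We determine the limit for every Gaussian tensor block model with a bounded number of clusters, up to an arbitrarily small power of the dimension. The order, dimensions, cluster proportions and block means are arbitrary. The limit is given by a nonlinear state evolution combined with a finite list of spectral conditions. One polynomial-time algorithm, which knows neither the core nor the proportions, attains it on all instances. The matching lower bound holds against all polynomial-time algorithms. It follows from the partite hypergraphic planted clique conjecture. It also follows from a conjecture on noisy sparse linear equations over large fields, which involves no planted subgraph. The reduction hands weak side information to the algorithm until the unexplained signal can be generated from a detection problem.

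## 1 Introduction

High-order clustering seeks the hidden partitions of the modes of a noisy block-constant tensor. Han, Luo, Wang and Zhang (2022) studied order-$d$ tensors of dimension $p$. They located the minimax statistical threshold at signal-to-noise ratio $p^{-(d-1)}$ and, under a hardness conjecture, the computational threshold at $p^{-d/2}$.

A minimax threshold says little about a given model. For example:

- *Fixed cores.* Many cores have no computational gap. Välimaa and Leskelä (2025) ask which structural properties produce one.
- *Small clusters.* A planted subtensor can be easy to detect and apparently hard to recover. Luo and Zhang (2022) needed a separate recovery conjecture for this regime.
- *Effects of different strengths.* A main effect too weak to classify any vertex can still make a three-way interaction accessible.

The last phenomenon is specific to $d\ge3$. Multiplying a high-order term by weak estimates of the labels produces lower-order terms, which improve the estimates in turn. The threshold depends on the whole trajectory of this feedback.

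We describe the feedback by a recursion on matrices of bounded size. Suppose the clusters have been merged into groups, and the group of each vertex is revealed. We call the grouping a *trap* if the recursion stays weak and every remaining interaction is below its spectral threshold.

**Theorem 1 (Informal results).** *Fix $\varepsilon>0$, the order and the numbers of clusters. Consider a Gaussian tensor block model with core $\mathcal S$ and largest dimension $p$.*

- *If no trap merges two clusters, exact clustering takes polynomial time at core $p^{\varepsilon}\mathcal S$ (Theorem 2).*
- *If some trap merges two clusters, then at core $p^{-\varepsilon}\mathcal S$ no polynomial-time algorithm achieves even weak recovery inside its groups. This assumes either Conjecture 1 or Conjecture 2 (Theorems 3 and 4).*
- *Under the same assumption, a single algorithm succeeds at $p^{2\varepsilon}\mathcal S$ whenever any polynomial-time algorithm succeeds at $\mathcal S$ (Corollary 1).*

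Section 5.3 gives explicit thresholds for the three examples. It also gives a computational lower bound for dense Bernoulli block models, a case left open by Han et al. (2022).

### 1.1 Related Literature

Reductions to tensor clustering appear in Luo and Zhang (2022) and Han et al. (2022). Brennan and Bresler (2020) introduced the partite conjecture, and our random tables are a version of their dense Bernoulli rotations. Rejection kernels, Gaussian cloning and verification on a held-out copy come from Ma and Wu (2015) and Brennan, Bresler and Huleihel (2018). For graphs, Bresler and Jiang (2023) obtained part of the detection-recovery gap by a reduction.

Richard and Montanari (2014) analyzed unfolding and the benefit of side information in tensor PCA. Lesieur et al. (2017) studied tensor state evolution. Evidence that such methods are optimal for estimation comes mostly from low-degree polynomials (Schramm and Wein, 2022; Montanari and Wein, 2022; Fu and Sohn, 2026). These bounds can be sharp in the constant, but they cover particular models and a restricted class of algorithms. Our successive revelation of information is inspired by the conditioning method of Bolthausen (2014).

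The invariant in Corollary 2 is related to the distribution complexity of Feldman, Perkins and Vempala (2018), the marginal order of Kunisky (2024), and the leap of Abbe, Boix-Adserà and Misiakiewicz (2023). Bresler and Harbuzova (2026) reduced noisy parity to tensor PCA by multiplying pairs of equations. We combine that step with a Fourier transform to reach sparse planted signals.

### 1.2 Organizations

Section 2 introduces the model and traps. Section 3 describes the algorithm, and Section 4 states its guarantee. Section 5 gives the computational limit and its consequences. Section 6 discusses limitations, and Section 7 outlines the proofs, which are given in full in the appendices.

## 2 Multiway Tensor Block Model

### 2.1 Notations and Preliminaries

The order $d\ge2$ and the numbers of clusters $r_1,\dots,r_d$ are fixed, and $r=\max_k r_k$. All other parameters may vary with $p=\max_kp_k\to\infty$. We write "w.h.p." for probability $1-o(1)$. Constants in $\lesssim$ do not depend on $p$.

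The mode-$k$ product is $\times_k$, and $S_k$ is the mode-$k$ matricization of $\mathcal S$. Kronecker products are ordered to match it. We write $\|\cdot\|$ for the Euclidean or spectral norm, and $\preceq$ for the positive semidefinite order.

Algorithms are randomized and use real arithmetic. Sampling from explicit densities and evaluating Gaussian integrals of bounded dimension have unit cost. Hardness assumptions refer to this model and allow advice that depends only on the problem size.

### 2.2 Tensor block model

Mode $k$ has $p_k$ vertices. Their labels $z_{k,i}\in[r_k]$ are independent with law $\pi_k$, and $M_k\in\{0,1\}^{p_k\times r_k}$ is the membership matrix. We observe

$$\mathcal Y=\mathcal X+\mathcal E,\qquad \mathcal X=\mathcal S\times_1M_1\cdots\times_dM_d ,$$

where $\mathcal E$ has independent $N(0,1)$ entries. We call this model $\mathrm{TBM}(\mathcal S)$. *Exact clustering* means recovering all $d$ partitions.

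Labels of different modes are treated as different symbols. For a label $a$ of mode $k$, let $N_a=p_k\pi_k(a)$.

**Assumption 1.** For a constant $c_0>0$, we have $\min_aN_a\ge p^{c_0}$ and $\|\mathcal S\|_\infty\le p^{1/c_0}$.

This is assumed throughout. W.h.p., every cluster then has size $(1+o(1))N_a$.

### 2.3 State evolution and traps

A *grouping* $P$ partitions each label set $[r_k]$ into groups. It is *discrete* if all groups are singletons. In each group, fix a most likely label as its leader and call the other labels *free*. For a label $a$ with leader $\bar a$, put

$$n_a=\sum_{b\text{ in the group of }a}N_b,\qquad \nu_a=\frac{N_a}{n_a},\qquad \omega_a=\max\{1,\sqrt{n_a}\,\nu_a\},\qquad \delta_a=e_a-e_{\bar a}.$$

Let $Q\succeq0$. *Side information of strength $Q$* about a vertex with label $z$ consists of its group and the vector $Q^{1/2}e_z+N(0,I)$. Let $w\in\mathbb R^{r_k}$ be the resulting posterior of $z$, and let $\Sigma_k(Q)=\mathbb E\,ww^\top$.

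Strengths of independent observations add, and posteriors form a martingale. Hence $\Sigma_k$ is nondecreasing in $Q$. The *state evolution* of $P$ is

$$Q_k^{(0)}=0,\qquad \Sigma_k^{(t)}=\Sigma_k(Q_k^{(t)}),\qquad Q_k^{(t+1)}=S_k\Big(\bigotimes_{l\ne k}p_l\Sigma_l^{(t)}\Big)S_k^\top . \tag{1}$$

By induction, both sequences are nondecreasing in $t$.

An *interaction* is a tuple $\mathbf a=(a_k)_{k\in A}$ of free labels, indexed by a nonempty set $A$ of modes. Its *order* is $|A|$. Let $\mathcal S_{\mathbf a}$ be $\mathcal S$ multiplied by $\delta_{a_k}^\top$ in each mode $k\in A$. The *energy* of $\mathbf a$ is

$$E_t(\mathbf a)=\mathrm{vec}(\mathcal S_{\mathbf a})^\top\Big(\bigotimes_{l\notin A}p_l\Sigma_l^{(t)}\Big)\mathrm{vec}(\mathcal S_{\mathbf a}).$$

For a single label, $E_t(a)=\delta_a^\top Q_k^{(t+1)}\delta_a$.

**Definition 1.** Let $0<\varepsilon<1$ and $T=\lceil3/\varepsilon\rceil$. The *score* of $\mathbf a$ is $E_T(\mathbf a)$ if $|A|=1$, and $E_T(\mathbf a)\prod_{k\in A}\omega_{a_k}$ if $|A|\ge2$. A grouping is an *$\varepsilon$-trap* of $\mathcal S$ if all its scores are at most $p^{-\varepsilon}$.

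The discrete grouping has no interactions, so it is always a trap.

## 3 Algorithms for High-order Clustering

We first split the data into a bounded number of independent copies, at a constant cost in signal (Lemma 1). To *guess* a quantity means to branch over polynomially many values. Every branch makes a bounded number of guesses.

The first guess is a set of *anchors*, one vertex for each label. The *contrast* of a free label $a$ is $(e_i-e_{i'})/\sqrt2$, where $i$ and $i'$ are the anchors of $a$ and $\bar a$.

### 3.1 Side-information iteration

**Algorithm 1.** The input is a grouping together with the group of every vertex. For $t=0,\dots,T$:

1. Let $W_k$ be the $p_k\times r_k$ matrix of posteriors given the current side information. At $t=0$ this is only the groups.
2. Let $U_k$ be an orthonormal basis for the span of the columns of $W_k$ and the coordinate vectors of the anchors.
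3. If $t<T$, then for each $k$ multiply a fresh copy by $U_l^\top$ in all modes $l\ne k$. Guess the matrices $O_l=U_l^\top M_l$ to inverse polynomial precision. Use Lemma 1 to turn the result into side information of strength $Q_k^{(t+1)}$, which replaces the current one.

Return $U_1,\dots,U_d$.

### 3.2 Spectral splitting

**Algorithm 2.** The input is an interaction $\mathbf a$ and the output of Algorithm 1.

1. Multiply a fresh copy by $U_l^\top$ in all modes $l\notin A$. Guess one index in each of these modes, leaving a tensor of order $|A|$.
2. Call $l\in A$ *heavy* if $|A|\ge2$ and $\omega_{a_l}>1$, and *light* otherwise. If at least two modes are heavy, the *pivot* is the heavy mode in which the group of $a_l$ has the fewest vertices. Otherwise the pivot is a light mode.
3. Contract each light mode $l$ other than the pivot with the contrast of $a_l$. Restrict each remaining mode $l$ to the group of $a_l$. Matricize along the pivot and make three copies $Y_1,Y_2,Y_3$.
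4. If the pivot is light, let $u$ be its contrast. Otherwise let $u$ be the top left singular vector of $Y_1$ after centering its columns.
5. Put $v=Y_2^\top u$. Split the pivot's group at the largest gap between consecutive sorted entries of $Y_3v$. The anchors determine which labels go to each side.

**Algorithm 3.** Start with one group in each mode. While the grouping is not an $\varepsilon$-trap, run Algorithm 1, and then run Algorithm 2 on an interaction with score above $p^{-\varepsilon}$. Discard a branch if a step cannot be carried out.

Among the branches that reach the discrete grouping, return the one whose fitted block means have the smallest residual sum of squares on a final copy.

## 4 Statistical Theory

The guarantee for Algorithm 3 is unconditional.

**Theorem 2 (Algorithmic guarantee).** *Run Algorithm 3 on $\mathrm{TBM}(p^\varepsilon\mathcal S)$, using the state evolution of $\mathcal S$. It takes polynomial time, and w.h.p. some branch ends with the true vertex groups of an $\varepsilon$-trap of $\mathcal S$. If the discrete grouping is the only $\varepsilon$-trap, it achieves exact clustering w.h.p.*

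## 5 Statistical and Computational Trade-offs

### 5.1 Hardness assumptions

A testing problem is *hard* if, for every polynomial-time test, the sum of the two error probabilities has a positive limit inferior.

**Conjecture 1 (Partite hypergraphic planted clique; Brennan and Bresler, 2020).** Fix $D\ge3$ and $c>0$. Divide $N$ vertices into $\kappa\le N^{1/2-c}$ equal parts. Under the null, each $D$-set is a hyperedge independently with probability $1/2$. Under the alternative, a clique is added on one uniformly chosen vertex from each part. This problem is hard.

The second assumption concerns a uniform secret $\sigma\in\mathbb F_q^N$, where $q=2^{\lceil\log_2N\rceil}$. An equation of arity $R$ has independent uniform indices $i_j\in[N]$ and coefficients $\alpha_j\in\mathbb F_q$, for $j\le R$. Under the alternative, its right side is $\sum_j\alpha_j\sigma_{i_j}$ with probability $\rho$ and is uniform otherwise. Under the null, it is always uniform.

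**Conjecture 2 (Noisy sparse linear equations).** There is $C_0\ge1$ such that, for every $c>0$ and infinitely many $R$, this problem is hard with $\rho=N^{-c}$ and $\lceil N^{R-C_0}\rho^{-2}\rceil$ independent equations.

For constant $\rho$, the spectral method of Kocurek and Manohar (2025) needs about $N(Nq)^{R/2-1}\asymp N^{R-1}$ equations. They support this dependence on $q$ by sum-of-squares bounds. The factor $\rho^{-2}$ is the one conjectured over $\mathbb F_2$ by Bresler and Harbuzova (2026). Conjecture 2 is our extrapolation of these two scalings, weakened by allowing any $C_0$.

Both conjectures lead to one Gaussian problem. For $j\in[D]$, let $x_j\in\{0,1\}^{[K]\times[q]}$ have ones exactly at the positions $(I,\sigma_{j,I})$, $I\in[K]$. The indices $\sigma_{j,I}\in[q]$ are independent and uniform. The problem is to distinguish a standard Gaussian tensor $\mathcal Z$ from

$$\mathcal G=\theta\,x_1\otimes\cdots\otimes x_D+\mathcal Z . \tag{2}$$

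**Hypothesis H.** For every $\eta>0$ and every sufficiently large even $D$, problem (2) is hard with $\theta=K^{-\eta D}$ and some $q=q(K)\in[K,K^{1+\eta}]$.

**Theorem 3.** *Each of Conjectures 1 and 2 implies Hypothesis H.*

### 5.2 Computational Limit

For a free label $a$ of mode $k$, define its centered indicator $\xi_a^0\in\mathbb R^{p_k}$ by

$$\xi^0_a(i)=\mathbb I\{z_{k,i}=a\}-\nu_a\,\mathbb I\{z_{k,i}\text{ is in the group of }a\}.$$

**Theorem 4 (Computational lower bound).** *Assume Hypothesis H. Let $P$ be an $\varepsilon$-trap of $\mathcal S$ with a free label $a$, and let $\zeta=\min(\varepsilon,c_0)/8$. Suppose a polynomial-time algorithm receives a sample of $\mathrm{TBM}(p^{-\varepsilon}\mathcal S)$ and the groups of all vertices, and returns a unit vector $u$. Then*

$$\mathbb P\big(\langle u,\xi_a^0\rangle\ge p^{-\zeta}\|\xi_a^0\|\big)\to0 .$$

*In particular, every polynomial-time algorithm achieves exact clustering with probability $o(1)$.*

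The statement applies along any infinite sequence of values of $p$, with $P$ and $a$ allowed to vary.

**Corollary 1 (Instance optimality).** *Assume Hypothesis H. There is a polynomial-time algorithm, depending only on $d$, the $r_k$, $c_0$ and $\varepsilon$, with the following property. If some polynomial-time algorithm clusters $\mathrm{TBM}(\mathcal S)$ exactly with probability bounded away from zero, then this algorithm clusters $\mathrm{TBM}(p^{2\varepsilon}\mathcal S)$ exactly w.h.p.*

### 5.3 Explicit thresholds

In this subsection $p_k\asymp p$, and Hypothesis H is assumed. We say *the threshold is $\lambda^2=p^\gamma$* if, for every $c>0$, exact clustering takes polynomial time when $\lambda^2\ge p^{\gamma+c}$ and is impossible in polynomial time when $\lambda^2\le p^{\gamma-c}$.

**Corollary 2 (Fixed cores).** *Let the $\pi_k$ be fixed. Let $\mathcal S=\lambda\mathcal S_0$, where $\mathcal S_0$ is fixed and has distinct slices in every mode. For a non-discrete grouping $P$, let $\ell(P)$ be the least order of an interaction with $E_0>0$. Put $\ell=\max\{2,\max_P\ell(P)\}$. Then $\ell\le d$, and the threshold is $\lambda^2=p^{-d+\ell/2}$.*

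The threshold meets the statistical exponent $-(d-1)$ exactly when $\ell=2$. It equals the minimax exponent $-d/2$ exactly when $\ell=d$.

**Corollary 3 (Weak main effects).** *Let $d=3$, with uniform labels $s_k\in\{\pm1\}$. Let $\mathcal S=\mu(s_1+s_2+s_3)+\lambda s_1s_2s_3$, with $\mu^2=p^{-2-b}$ and $b>0$. The threshold is $\lambda^2=p^{-2+\min(b,1/2)}$.*

**Corollary 4 (Planted subtensor).** *Let each mode have two clusters, one of expected size $p^\alpha$ with $0<\alpha<1$. Let the mean be $\lambda$ on the product of these clusters and zero elsewhere. The threshold is $\lambda^2=p^{-(d-1)\max(2\alpha-1,0)}$.*

This is the recovery threshold of Luo and Zhang (2022), now derived from a detection conjecture alone.

**Corollary 5 (Bernoulli noise).** *Let $\mathcal B$ have entries in $[p^{-\varepsilon/2},1-p^{-\varepsilon/2}]$, and suppose $p^{2\varepsilon}\mathcal B$ has a non-discrete $\varepsilon$-trap. Then the conclusion of Theorem 4 holds for independent Bernoulli entries with block means $\mathcal B$. In particular, the lower bound of Corollary 2 holds for $\mathcal B=\frac12+\lambda\mathcal S_0$.*

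## 6 Discussion

Under Hypothesis H, state evolution, matricization and a bounded number of guessed vertices capture polynomial-time clustering in every model considered here.

The results have the following limits.

- They determine exponents, not constants.
- The algorithm is polynomial but impractical, and we report no experiments.
- Conjecture 1 is the partite variant of the conjecture used by Han et al. (2022), and we need it for large orders. We do not derive Hypothesis H from the non-partite variant or from planted clique in graphs. In particular, we do not settle the equivalence question of Luo and Zhang (2020).
- Growing numbers of clusters and sparse Bernoulli observations are not covered.

## 7 Proof Sketches and Technical Overview of Main Results

For Theorem 2, the algorithm reproduces the side information in (1). A large score then separates two labels of one group. This can happen only a bounded number of times.

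For Theorem 4, the reduction samples the side information itself and expands $\mathcal X$ around the posterior means.

- Terms of order at least two in the centered labels are small enough to be generated from (2).
- Terms of order one can be much larger. We write them as a telescoping sum and generate each increment from the next round of side information.
- In a trap these increments shrink by a factor $p^{-\varepsilon}$ per round, so the last one is negligible.

The actual labels are read from random tables at the hidden indices of (2). Estimating them would therefore solve (2).

## A Proofs of Main Results

The technical lemmas used here are proved in Appendix C.

### A.1 Proof of Theorem 2

There are at most $dr$ rounds, and each uses $dT+1$ copies. Every copy therefore has core $\lambda\mathcal S$ with $\lambda\asymp p^\varepsilon$, and the number of branches is polynomial.

We follow the branch with correct guesses. It suffices to show that a round started from the true groups of a fixed grouping succeeds w.h.p. A union bound over the finitely many rounds and groupings then applies.

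**Step 1 (Side information).** We show by induction that the joint law of the labels and the side information at time $t$ is within $o(1)$, in total variation, of the law in Section 2.3. This is clear at $t=0$. Given the claim at time $t$, Lemma 2 yields w.h.p.

$$O_l^\top O_l\succeq I,\qquad O_l^\top O_l\succeq \frac{p_l\Sigma_l^{(t)}}{C\log p}. \tag{3}$$

After multiplication by the $U_l^\top$, vertex $i$ of mode $k$ has the observation

$$\lambda Fe_{z_{k,i}}+N(0,I),\qquad F=\Big(\bigotimes_{l\ne k}O_l\Big)S_k^\top .$$

The noises are independent across vertices, and independent of the labels and the past.

Let $\hat O_l$ be $O_l$ rounded to a fine enough polynomial grid, and define $\hat F$ accordingly. By (3), $\hat O_l^\top\hat O_l\succeq O_l^\top O_l/2$. Hence $\lambda^2\hat F^\top\hat F\succeq Q_k^{(t+1)}$ for large $p$. Also $\lambda\|F-\hat F\|\le1/p$.

Lemma 1 now produces side information of strength $Q_k^{(t+1)}$, with an error of at most $1/p$ in each mean. The total variation error is $O(p^{-1/2})$, which completes the induction.

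**Step 2 (A strong direction).** Apply (3) at time $T$. In step 1 of Algorithm 2, some choice of indices leaves a block model whose core, multiplied by all the $\delta_{a_l}^\top$, is a number $\Lambda$ with

$$\Lambda^2\gtrsim\lambda^2E_T(\mathbf a)/(\log p)^d .$$

Since the score exceeds $p^{-\varepsilon}$,

$$\Lambda^2\prod_{l\text{ heavy}}\omega_{a_l}\ge p^{\varepsilon/2}. \tag{4}$$

Write $Y_j=X+Z_j\in\mathbb R^{n\times n'}$. Each row of $X$ depends only on the label of its vertex. We claim that $u$ is orthogonal to the all-ones vector and that, w.h.p.,

$$s^2:=\|X^\top u\|^2\gtrsim p^{\varepsilon/2}\max\{\|u\|_1^2,\ \|u\|_1\sqrt{n'}\}. \tag{5}$$

Suppose the pivot is light, so $\|u\|_1=\sqrt2$. If no mode is heavy, then $n'=1$ and $s^2\asymp\Lambda^2$. If mode $l$ is heavy, the values of $X^\top u$ on the clusters $a_l$ and $\bar a_l$ differ by a constant multiple of $\Lambda$. Thus $s^2\gtrsim\Lambda^2N_{a_l}\asymp\Lambda^2\omega_{a_l}\sqrt{n'}$. In both cases (4) gives (5).

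Suppose the pivot is heavy, so $n\le n'$. Let $J$ be the centering projection. In each heavy mode $l$, take the vector that averages over cluster $a_l$ and subtracts the average over $\bar a_l$. It is centered and has squared norm $O(1/N_{a_l})$. Testing $JX$ against the tensor product of these vectors gives

$$\|JX\|_F^2\gtrsim\Lambda^2\prod_{l\text{ heavy}}N_{a_l}\gtrsim p^{\varepsilon/2}\sqrt{nn'} .$$

As $X$ has rank at most $r$, the same bound holds for $\|JX\|^2$.

Standard Gaussian bounds give $\|Z_1Z_1^\top-n'I\|\lesssim\sqrt{nn'}$ and $\|JXZ_1^\top\|\lesssim\|JX\|\sqrt n$ w.h.p. Both are $o(\|JX\|^2)$. So, uniformly over centered unit vectors $y$,

$$\|Y_1^\top y\|^2-n'=\|X^\top y\|^2+o(\|JX\|^2).$$

The maximizer $u$ therefore has $s^2\ge\|JX\|^2/2$. Since $\|u\|_1\le\sqrt n$, (5) follows.

**Step 3 (Splitting).** We have $v=X^\top u+N(0,I_{n'})$. W.h.p., $\langle X^\top u,v\rangle\ge s^2/2$ and $\|v\|\lesssim s+\sqrt{n'\log p}$. By (5),

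$$\langle u,Xv\rangle/\|v\|\gtrsim p^{\varepsilon/4}\|u\|_1 .$$

Because $u$ is centered, the entries of $Xv/\|v\|$ have range $\gtrsim p^{\varepsilon/4}$. They take at most $r$ values. The noise in $Y_3v/\|v\|$ is uniformly $O(\sqrt{\log p})$. Hence the largest gap splits the group into two nonempty unions of clusters. This proves the first assertion.

**Step 4 (Selection).** Suppose the only trap is discrete. Then the true partitions are among the candidates.

Consider a grouping that merges just two labels of one mode. It is not a trap, and $\Sigma_l^{(t)}=\mathrm{diag}(\pi_l)$ in all other modes. Its only interaction has order one. It follows that, in the final copy, the mean slices of the two labels have squared distance $\gtrsim\lambda^2p^{-\varepsilon}\asymp p^\varepsilon$.

A wrong candidate has at most $r_k$ parts in mode $k$, so it places two vertices with different labels together. The distance $b$ from the signal to its space of block-constant tensors thus satisfies $b^2\gtrsim p^\varepsilon$.

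The candidates are independent of the noise in the final copy, and their spaces have bounded dimension. By a union bound, each wrong residual sum of squares exceeds the true one by at least $b^2-Cb\sqrt{\log p}-C\log p>0$. $\square$

### A.2 Proof of Theorem 4

Call the given free label $a_*$. Suppose the probability in the theorem stays above a positive constant for infinitely many $p$. We construct a test for (2) whose error tends to zero along this sequence.

Put $\gamma=\min(\varepsilon,c_0)/(20d)$ and $\eta=\gamma/(3d)$. Take a large even integer $h$, and set

$$D=dh,\qquad K=\lceil p^{1/(2h)}\rceil .$$

For large $h$ and $p$, we have $K\le p^{\gamma/2}$ and $K^{3\eta D}=p^{\gamma/2+o(1)}$. Assign $h$ of the $D$ modes of $\mathcal G$ to each mode of the block model. We call these *axes*.

Split $\mathcal G$ into $O(\log p)$ independent copies and hold one out. Contracting an axis with the normalized all-ones vector multiplies the amplitude by $\sqrt{K/q}\ge K^{-\eta/2}$. After any number of such contractions, each copy still has a known squared amplitude of at least

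$$K^{-3\eta D}/O(\log p)\ge p^{-\gamma}. \tag{6}$$

Steps 1–4 describe one trial under the alternative, for a fixed value of the hidden indices $\sigma$.

**Step 1 (Side information and labels).** Draw temporary labels. Use them to generate the groups and, for $t=1,\dots,T$, independent observations of strength $Q_k^{(t)}-Q_k^{(t-1)}$ for every vertex. Then discard the temporary labels.

Let $W_k^{(t)}$ be the matrix of posteriors after $t$ observations. Write $W_k=W_k^{(T)}$, with rows $w_i$.

Consider a group of mode $k$ with expected size $n$. Let $j\le h$ be the least positive integer with $K^{2j}\ge n$, so that $K^j\le K\sqrt n$. Divide its vertices evenly into cells indexed by $I\in[K]^j$. W.h.p. each cell has at most $3\sqrt n$ vertices.

For each vertex $i$ and each $s\in[q]^j$, independently draw a label $L_i(s)$ from $w_i$. For $i$ in cell $I$, define

$$z_{k,i}=L_i(\sigma_I).$$

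Here $\sigma_I$ lists the hidden indices at positions $I_1,\dots,I_j$ on the first $j$ axes of mode $k$. The test does not know these labels. Given the side information, they are independent with laws $w_i$. So labels and side information have exactly the joint law of Section 2.3.

For a free label $a$, put $\xi_a(i)=\mathbb I\{z_{k,i}=a\}-w_i(a)$. Define a known matrix $H_a$ by

$$H_a[i,(I,s)]=\mathbb I\{i\text{ is in cell }I\text{ of the group of }a\}\,\big(\mathbb I\{L_i(s)=a\}-w_i(a)\big).$$

It maps the tensor product of the hidden vectors on those $j$ axes to $\xi_a$.

The matrix $H_a$ is block diagonal. Given the side information, its entries are independent, centered and bounded by one. By Lemmas 3 and 4, w.h.p. their variances are at most $p^{o(1)}\nu_a$. Each block has at most $3\sqrt{n_a}$ rows and $q^j\le K^{1+\eta D}\sqrt{n_a}\le p^\gamma\sqrt{n_a}$ columns.

We use the matrix Bernstein inequality (Tropp, 2012). For entries as above, with variances at most $v$ and both dimensions at most $m\le p^{O(1)}$, it bounds the norm by $O(\sqrt{vm\log p}+\log p)$ outside any prescribed inverse polynomial probability. Hence w.h.p.

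$$\|H_a\|^2\le p^{2\gamma}\omega_a\quad\text{for all free }a. \tag{7}$$

**Step 2 (Decomposition).** We have $M_k=W_k+\sum_{a\text{ free}}\xi_a\delta_a^\top$. Substitute this in every mode of $\mathcal X$.

The term of order zero is known. An interaction of order at least two contributes

$$\mathcal X_{\mathbf a}=\Big(\bigotimes_{k\in A}\xi_{a_k}\Big)\otimes V_{\mathbf a},$$

with modes in their original order. Here $V_{\mathbf a}$ is the known tensor obtained by multiplying $\mathcal S_{\mathbf a}$ by $W_l$ in each mode $l\notin A$. By independence across modes, $\mathbb E\|V_{\mathbf a}\|_F^2=E_T(\mathbf a)$.

For the terms of order one, define

$$G_{k,t}=\Big(\bigotimes_{l\ne k}W_l^{(t)}-\bigotimes_{l\ne k}W_l^{(t-1)}\Big)S_k^\top ,$$

where the second product is zero at $t=0$. The martingale property and independence across modes give

$$\mathbb E\,G_{k,t}^\top G_{k,t}=Q_k^{(t+1)}-Q_k^{(t)} . \tag{8}$$

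The order-one term of mode $k$ has matricization

$$(M_k-W_k)\sum_{t=0}^TG_{k,t}^\top=\sum_{t<T}M_kG_{k,t}^\top-W_k\sum_{t<T}G_{k,t}^\top+(M_k-W_k)G_{k,T}^\top .$$

The middle term is known. Each row of $M_k-W_k$ combines the $\delta_a^\top$ with coefficients of size at most one. By (8) and Lemma 4, the last term has expected squared norm $O(p\cdot p^{-5/2})$.

Thus

$$\mathcal X=\text{known}+\sum_k\sum_{t<T}\mathcal X_{k,t}+\sum_{|A|\ge2}\mathcal X_{\mathbf a}+\mathcal R,\qquad \mathbb E\|\mathcal R\|_F^2=o(1), \tag{9}$$

where $\mathcal X_{k,t}$ has mode-$k$ matricization $M_kG_{k,t}^\top$.

**Step 3 (Generating the pieces).** Let $L$ be one more than the number of terms in the two sums of (9), and let $\beta=\sqrt L\,p^{-\varepsilon}$. We generate $\beta$ times each term, plus standard Gaussian noise.

For $\mathcal X_{k,t}$, write $\Delta Q$ for the right side of (8). Almost surely $G_{k,t}$ vanishes on the kernel of $\Delta Q$. Also

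$$\mathbb E\,\mathrm{tr}\big(\Delta Q^{+}G_{k,t}^\top G_{k,t}\big)\le r,$$

where $\Delta Q^+$ is the pseudoinverse. By Markov's inequality, $\beta^2G_{k,t}^\top G_{k,t}\preceq\Delta Q$ w.h.p. Lemma 1 then converts observation $t+1$ of vertex $i$ into $\beta G_{k,t}e_{z_{k,i}}+N(0,I)$, which is the required row.

For $\mathcal X_{\mathbf a}$, take a fresh copy of $\mathcal G$. Apply $H_{a_k}$ on the appropriate axes for each $k\in A$, contract all unused axes, and take the tensor product with $V_{\mathbf a}$. By Markov's inequality, (7) and the trap condition, w.h.p.

$$\beta^2\|V_{\mathbf a}\|_F^2\prod_{k\in A}\|H_{a_k}\|^2\le p^{(2d+1)\gamma-\varepsilon}\le p^{-\gamma}.$$

By (6), the linear map that produces the mean $\beta\mathcal X_{\mathbf a}$ has norm at most one. Lemma 1 applies again.

The trial is abandoned if a norm condition fails. For the analysis, we replace the affected piece by its intended mean plus fresh noise. This changes the experiment with probability $o(1)$.

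**Step 4 (The noise has the correct law).** The matrix $G_{k,t}$ depends only on side information up to time $t$. Condition on the labels, that side information, and the auxiliary noise used for earlier pieces. The noises of the $d$ pieces indexed by $t$ are then independent standard Gaussian tensors. By induction on $t$, all these noises are mutually independent and independent of the labels.

The noises of the pieces $\mathcal X_{\mathbf a}$ are independent standard Gaussian tensors given all the preceding variables and the tables.

Add one further piece of pure noise. Sum the $L$ pieces, divide by $\sqrt L$, and add $p^{-\varepsilon}$ times the known part of (9). The result is $p^{-\varepsilon}(\mathcal X-\mathcal R)$ plus standard Gaussian noise independent of the labels.

The pure-noise piece is independent of $\mathcal R$ and of everything else. Shifting its mean to restore $\mathcal R$ costs $o(1)$ in total variation. Therefore the labels, the groups and the output are jointly within $o(1)$ of $\mathrm{TBM}(p^{-\varepsilon}\mathcal S)$.

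**Step 5 (Verification).** Run the supposed algorithm and put $\psi=H_{a_*}^\top u$. If $\psi\ne0$, contract the held-out copy with $\psi/\|\psi\|$ on the appropriate axes, and with normalized all-ones vectors elsewhere. Call the result $\tau$. Under the null, $\tau\sim N(0,1)$.

Under the alternative, $\tau$ is conditionally normal with variance one. Its mean is $\langle u,\xi_{a_*}\rangle/\|\psi\|$ times an amplitude satisfying (6).

Since $\nu_{a_*}\le1/2$, we have $\|\xi^0_{a_*}\|^2\gtrsim N_{a_*}$ w.h.p. Lemma 3, with $Q'=0$, and Markov's inequality give

$$\|\xi_{a_*}-\xi^0_{a_*}\|^2\le p^{\gamma-\varepsilon}N_{a_*}\quad\text{w.h.p.}$$

So $\langle u,\xi_{a_*}\rangle\gtrsim p^{-\zeta}\sqrt{N_{a_*}}$ when the algorithm succeeds. Assumption 1 gives $\omega_{a_*}\le p^{-c_0/2}N_{a_*}$. By (6) and (7), the mean of $\tau$ is then positive, with square

$$\gtrsim p^{c_0/2-2\zeta-3\gamma}\ge p^{c_0/8}.$$

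Run $\lceil\log p\rceil$ trials with separate copies and fresh randomness. Declare the alternative if some trial has $\tau>\log p$. The error under the null is $o(1)$. Under the alternative, the trials are independent given $\sigma$, and each produces a large mean with probability bounded away from zero. So that error is also $o(1)$.

The running time is polynomial in $K$. This contradicts Hypothesis H.

Finally, an exact clustering yields $u=\xi^0_{a_*}/\|\xi^0_{a_*}\|$ with probability at least $1/r$, by guessing which estimated cluster is $a_*$. This proves the last assertion. $\square$

## B Additional Proofs

### B.1 Proof of Theorem 3

Let $f$ be the standard normal density.

**From Conjecture 1.** Take $\kappa=DK$ parts of size $q=\lfloor K^{1+\eta}\rfloor$. This is within the range of the conjecture. Divide the parts into $D$ collections of $K$, and keep the hyperedge indicators with one vertex in each collection.

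Replace each one by a sample from $N(\theta,1)$. Replace each zero by a sample from the density proportional to $\max\{2f(y)-f(y-\theta),0\}$. The truncation matters only for $y>(\log2)/\theta$, a region of superpolynomially small mass.

Up to this error, a fair bit becomes $N(0,1)$, and a clique entry becomes $N(\theta,1)$. This is problem (2).

**From Conjecture 2.** Write $D=2j$. Take $c=(2j+2C_0+1)/4$ and an admissible $R\ge3j+1$. The number of equations is $m\asymp N^{R+j+1/2}$. Let $N=(R+j)K$, so $K\le q\lesssim K$.

Divide the variables into $R-j$ *key blocks* and $2j$ *output blocks*, each of size $K$. Keep a Poisson number of equations with mean $m/2$, which is possible w.h.p.

An equation has *type I* if its first $R-j$ indices lie in the key blocks, in order, and its last $j$ lie in the first $j$ output blocks, in order. *Type II* is defined in the same way with the last $j$ output blocks. Each type has constant probability. The *key* of such an equation consists of its first $R-j$ indices and coefficients.

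There are $(Kq)^{R-j}\asymp N^{2R-2j}\gg m$ keys. Independently, each occurs in both types with probability $\asymp(m/N^{2R-2j})^2$. W.h.p. there are $\asymp N^{4j+1}$ such keys.

Let $\chi(b)=(-1)^{\mathrm{Tr}\,b}$, where $\mathrm{Tr}:\mathbb F_q\to\mathbb F_2$ is the trace. For each such key, choose one equation of each type at random and multiply the values of $\chi$ on their right sides. The key cancels. Under the alternative, the product is a sign with mean

$$\rho^2\prod_{l=1}^{D}\chi(\alpha_l\sigma_{l,i_l}),$$

where $(i_l,\alpha_l)_{l\le D}$ is uniform in $([K]\times\mathbb F_q)^D$.

No equation is used twice, so these signs are independent given the secret and the left sides. There are only $O(N^{4j})$ index tuples, so w.h.p. all occur. Keep one sign for each tuple.

Put $\mu=\rho^2/\sqrt N=N^{-j-C_0-1}$. Replace a sign $b$ by a sample from the density

$$\tfrac12\{f(y-\mu)+f(y+\mu)\}\,\{1+b\,g(y)\},$$

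where $g(y)$ is $\rho^{-2}\tanh(\mu y)$ clipped to $[-1,1]$. This is a density because $g$ is odd.

If $b$ has mean $\pm\rho^2$, the output density equals $f(y\mp\mu)$ for $|y|\le\sqrt N$. If $b$ is fair, the output has $\chi^2$-divergence $O(\mu^4)$ from $f$. Since $N^{4j}\mu^4\to0$, the total error is $o(1)$ under both hypotheses.

For each variable, apply the orthogonal matrix $(q^{-1/2}\chi(\alpha s))_{s,\alpha}$ to its coefficient index. It maps $(\chi(\alpha\sigma_{l,i}))_\alpha$ to $\sqrt q\,e_{\sigma_{l,i}}$ and preserves the noise. We obtain (2) with amplitude $\mu q^j\asymp K^{-C_0-1}$.

When $\eta D>C_0+1$, Lemma 1 lowers this amplitude to $K^{-\eta D}$. $\square$

### B.2 Proofs of the corollaries

**Corollary 1.** Round $\mathcal S$ and the $\pi_k$ to a sufficiently fine polynomial grid, giving a core $\tilde{\mathcal S}$. At both signal levels, this changes the joint law of labels and data by $o(1)$. The competing algorithm therefore succeeds on the rounded model.

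By Theorem 4, $p^\varepsilon\tilde{\mathcal S}$ has no non-discrete $\varepsilon$-trap for large $p$. Run Algorithm 3 for every grid point, pool the candidates, and perform one final selection. There are polynomially many grid points, and the selection does not use the parameters. Theorem 2 and Step 4 of its proof apply.

**Corollary 2.** If all energies $E_0$ of a grouping vanished, expanding around $W_k^{(0)}$ would show that $\mathcal X$ is constant on groups. Distinct slices exclude this, so $\ell(P)\le d$.

All $\omega_a\asymp\sqrt p$. A score of order $j$ is therefore $O(\lambda^2p^{d-\max(j,2)/2})$, and it has this order of magnitude when $E_0>0$.

If $\ell(P)=1$, the largest score is $\asymp\lambda^2p^{d-1}$. If $\ell(P)\ge2$, then $Q_k^{(1)}$ carries no information within groups, so $\Sigma_k^{(t)}$ is constant in $t$. The largest score is then $\asymp\lambda^2p^{d-\ell(P)/2}$. Apply Theorems 2 and 4 with $\varepsilon$ small.

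**Corollary 3.** Consider one group per mode. Let $\tau_t$ be the second moment of the posterior mean of $s_k$. By symmetry, (1) becomes

$$\tau_0=0,\qquad \tau_{t+1}\asymp\min\{1,\ p^2\mu^2+p^2\lambda^2\tau_t^2\}.$$

The scores of orders one, two and three are comparable to

$$p^2\mu^2+p^2\lambda^2\tau_T^2,\qquad p^2\lambda^2\tau_T,\qquad p^{3/2}\lambda^2 .$$

Below the stated threshold, $\tau_t\asymp p^{-b}$ for $1\le t\le T$, and all scores are polynomially small. Above it, one of the last two is polynomially large. Every other non-discrete grouping has a score $\gtrsim p^2\lambda^2$.

These conclusions persist when the core is multiplied by $p^{\pm\varepsilon}$ for small $\varepsilon$, so Theorems 2 and 4 apply.

**Corollary 4.** Consider one group per mode. The small cluster is the free label, and $\omega=\max\{1,p^{\alpha-1/2}\}$. Its diagonal entry in $p_k\Sigma_k^{(t)}$ is at least of order $p^{2\alpha-1}$. By Lemma 3, it has exactly this order while the order-one energies are at most one.

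In that range, an interaction of order $j$ has energy $\asymp\lambda^2p^{(2\alpha-1)(d-j)}$. The largest score is thus $\asymp\lambda^2p^{(d-1)\max(2\alpha-1,0)}$.

In a mode whose labels are known, the factor $p^{2\alpha-1}$ is replaced by $p^\alpha\ge\max\{1,p^{2\alpha-1}\}$. Hence every other non-discrete grouping has a score at least this large. Apply Theorems 2 and 4.

**Corollary 5.** Theorem 4 applies to $\mathcal Y\sim\mathrm{TBM}(p^\varepsilon\mathcal B)$. Draw Bernoulli entries with means $p^{-\varepsilon}\mathcal Y$ clipped to $[0,1]$. Given the labels, they are independent, and their means are within $e^{-\Omega(p^\varepsilon)}$ of those prescribed by $\mathcal B$. This reduces the Gaussian model to the Bernoulli model.

For the last statement, adding a constant to the core changes no score. $\square$

## C Technical Lemmas

**Lemma 1 (Gaussian simulation).** *If $\|B\|\le1$, a sample of $N(\mu,I)$ can be converted into a sample of $N(B\mu,I)$. In particular:*

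- *It can be split into $L$ independent samples of $N(\mu/\sqrt L,I)$.*
- *If $G^\top G\preceq F^\top F$, a sample of $N(Fx,I)$ can be converted into one of $N(Gx,I)$ without knowing $x$.*

*Proof.* Multiply by $B$ and add independent $N(0,I-BB^\top)$ noise. For the first item, stack $L$ copies of $I/\sqrt L$. For the second, take $B=GF^+$. $\square$

**Lemma 2 (Overlaps).** *Let $W$ be the posterior matrix of mode $k$ for side information of strength $Q$, and let $\Sigma=\Sigma_k(Q)$. Form $U$ from $W$ and correct anchors as in Algorithm 1, and put $O=U^\top M_k$. Then $O^\top O\succeq I$, and w.h.p. $p_k\Sigma\preceq C(\log p)\,O^\top O$.*

*Proof.* The entries of $M_ky$ at the anchors are the entries of $y$. Hence $\|Oy\|\ge\|y\|$.

Let $B=(p_k\Sigma+(\log p)I)^{-1/2}$. The rows of $W$ are independent with norm at most one, so

$$\mathbb E\|B(W^\top W-p_k\Sigma)B\|_F^2\le p_k\,\mathbb E\|Bw\|^4\le r/\log p .$$

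Thus $p_k\Sigma\preceq2W^\top W+(\log p)I$ w.h.p.

Let $\Pi$ project onto the column space of $W$. Given the side information, the rows of $M_k-W$ are independent and centered, with mean squared norm at most one. Therefore $\mathbb E\|\Pi(M_k-W)\|_F^2\le r$. W.h.p., for every $y$,

$$\|Wy\|\le\|\Pi M_ky\|+\sqrt{\log p}\,\|y\|\le(1+\sqrt{\log p})\|Oy\| .$$

Combining the two bounds proves the lemma. $\square$

**Lemma 3 (Weak side information).** *In mode $k$, let $w'$ be the posterior from side information of strength $Q'$. Let $w$ be the posterior after a further independent observation of strength $Q''$. Suppose $\delta_b^\top(Q'+Q'')\delta_b\le1$ for all free $b$, and put $\Delta(b)=\delta_b^\top Q''\delta_b$. Then, for free $a$,*

$$p_k\,\mathbb E\,(w(a)-w'(a))^2\lesssim n_a\nu_a^2\Big(\Delta(a)+\sum_b\nu_b\Delta(b)\Big),$$

*where $b$ ranges over the free labels in the group of $a$. W.h.p., $w(a)\le p^{o(1)}\nu_a$ at all vertices.*

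*Proof.* Outside the group of $a$, both posteriors give $a$ probability zero. Condition on this group, which has probability $n_a/p_k$, and on the first observation.

Let $\mathbb P_b$ be the law of the second observation given label $b$. By Bayes' rule and convexity of $\chi^2$ in its second argument, the conditional mean square is

$$w'(a)^2\,\chi^2\Big(\mathbb P_a\,\Big\|\sum_bw'(b)\mathbb P_b\Big)\le w'(a)^2\sum_bw'(b)\,\chi^2(\mathbb P_a\|\mathbb P_b).$$

Here the sums include the leader, for which $\Delta=0$. Each $\mathbb P_b$ is Gaussian with identity covariance, so

$$\chi^2(\mathbb P_a\|\mathbb P_b)\le e^{2\Delta(a)+2\Delta(b)}-1\lesssim\Delta(a)+\Delta(b).$$

Next, $w'(b)\le r\nu_b\Gamma_b$, where $\Gamma_b$ is the likelihood ratio of $b$ against its leader for the first observation. Under every label in the group, $\log\Gamma_b$ is Gaussian with bounded mean and variance. Its exponential moments are bounded, and averaging proves the first claim.

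The same bound applied to $w$, together with a Gaussian tail bound, proves the second. $\square$

**Lemma 4 (Contraction in a trap).** *In an $\varepsilon$-trap, for every free label $a$ of mode $k$,*

$$\delta_a^\top Q_k^{(T+1)}\delta_a\le p^{-\varepsilon},\qquad \delta_a^\top\big(Q_k^{(T+1)}-Q_k^{(T)}\big)\delta_a\lesssim p^{-5/2}.$$

*Proof.* The first bound is the order-one trap condition. By monotonicity, Lemma 3 applies at all times up to $T$. Put

$$\Delta_t(a)=\delta_a^\top\big(Q_k^{(t)}-Q_k^{(t-1)}\big)\delta_a,\qquad v_t=\max_a\omega_a\Delta_t(a),$$

with the maximum over free labels of all modes. Then $v_1\le\sqrt p$.

Fix $1\le t\le T$, and let $\Delta w=w^{(t)}-w^{(t-1)}$ in mode $l$. For $b$ and $b'$ in one group, $\omega_b\nu_{b'}\le\sqrt{n_{b'}}\,\nu_{b'}\le\omega_{b'}$. Also $n_b\nu_b^2\le\omega_b^2$. Lemma 3 therefore gives

$$p_l\,\mathbb E\,\Delta w(b)^2\lesssim\omega_bv_t .$$

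Since $\Delta w=\sum_{b\text{ free}}\Delta w(b)\delta_b$,

$$p_l\big(\Sigma_l^{(t)}-\Sigma_l^{(t-1)}\big)=p_l\,\mathbb E\,\Delta w\Delta w^\top\preceq Cv_t\sum_{b\text{ free}}\omega_b\delta_b\delta_b^\top .$$

Telescope the Kronecker product in (1) one mode at a time, bounding the other factors by their values at time $T$. This yields

$$\Delta_{t+1}(a)\lesssim v_t\sum_{l\ne k}\ \sum_{b\text{ free in mode }l}\omega_b\,E_T\big((a,b)\big)\lesssim \frac{p^{-\varepsilon}v_t}{\omega_a},$$

where the last step is the order-two trap condition.

Thus $v_{t+1}\lesssim p^{-\varepsilon}v_t$, and $v_{T+1}\lesssim p^{1/2-\varepsilon T}\le p^{-5/2}$. Since $\omega_a\ge1$, the second bound follows. $\square$
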